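\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title[Szeg\H o theorems with several critical points]{On higher-order Szeg\H o theorems with several critical points of arbitrary real order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

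\begin{abstract}
For any distinct angles $\theta_j$ and any real $m_j>0$, we characterize finiteness of
\[
\int \prod_{j=1}^K (1-\cos(\theta-\theta_j))^{m_j}\log w(\theta)\,d\theta
\]
in terms of the Verblunsky coefficients $\alpha$, with no a priori assumption on them. The conditions are a nonlinear correction of those in Lukic's conjecture, which was recently disproved by Yan. For one critical point they reduce to $\alpha\in\ell^{2m+2}$ and $(1-S)^m\alpha\in\ell^2$, which extends Simon's conjecture to all real orders. For critical points in general position, we also find all multiplicities for which Lukic's conjecture is true.

The proofs rest on a sum rule whose coefficient side is a sum of squares.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\mu=w(\theta)\frac{d\theta}{2\pi}+d\mu_s$ be a probability measure on $\partial\D$ with infinite support. Its Schur function $f=f_0$ and the Schur iterates $f_n:\D\to\D$ are defined by
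\begin{equation}\label{schur}
\frac{1+zf(z)}{1-zf(z)}=\int\frac{e^{i\theta}+z}{e^{i\theta}-z}\,d\mu(\theta),\qquad zf_{n+1}=\Phi_{\alpha_n}(f_n),
\end{equation}
where $\alpha_n=f_n(0)$ and $\Phi_a(\xi)=(\xi-a)/(1-\bar a\xi)$. By Geronimus' theorem, the $\alpha_n$ are the Verblunsky coefficients of $\mu$. The coefficient of $z^p$ in $f_n$ is a polynomial in $\alpha_n,\dots,\alpha_{n+p}$ and their conjugates. With $\rho_n^2=1-|\alpha_n|^2$,
\[
f_n(z)=\alpha_n+\rho_n^2\alpha_{n+1}z+\rho_n^2(\rho_{n+1}^2\alpha_{n+2}-\bar\alpha_n\alpha_{n+1}^2)z^2+\cdots,
\]
and the part linear in $\alpha$ is $F_n(z)=\sum_{p\ge0}\alpha_{n+p}z^p$. See \cite{OPUC1} for these facts.

Szeg\H o's theorem says that $\log w$ is integrable exactly when $\alpha\in\ell^2$. Its higher-order versions seek conditions on $\alpha$ equivalent to
\begin{equation}\label{szego}
\int\prod_{j=1}^K(1-\cos(\theta-\theta_j))^{m_j}\log w(\theta)\frac{d\theta}{2\pi}>-\infty ,
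\end{equation}
where the critical points $z_j=e^{i\theta_j}$ are distinct. Up to a factor bounded above and below, integer $m_j$ give all nonnegative trigonometric polynomials with zeros. We allow all real $m_j>0$. Put
\[
t_j=1-\bar z_jz,\qquad P=\prod_j t_j^{m_j},\qquad M_j=\lceil m_j\rceil,\qquad d=\sum_jM_j .
\]
Let $\chi_j$ be the polynomial of degree less than $d$ such that $\chi_j-\delta_{ij}$ vanishes to order at least $M_i$ at $z_i$ for every $i$. Then $\sum_j\chi_j=1$. Write $\ip h\phi=\sum_p\hat h(p)\overline{\hat\phi(p)}$ for the $L^2(\frac{d\theta}{2\pi})$ pairing. We use the same sum when $h$ is a power series and $\phi$ a polynomial. Define the sequences
\[
(T_\phi\alpha)_n=\ip{f_n}\phi,\qquad (L_\phi\alpha)_n=\ip{F_n}{\phi}=\sum_{p\ge0}\overline{\hat\phi(p)}\,\alpha_{n+p}.
\]
This paper is mainly devoted to the following equivalence.

\begin{thm}\label{Tmain}
For any distinct $z_1,\dots,z_K\in\partial\D$ and any real $m_1,\dots,m_K>0$, the condition \eqref{szego} is equivalent to
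\begin{equation}\label{cond}
T_P\alpha\in\ell^2\qquad\text{and}\qquad T_{\chi_j}\alpha\in\ell^{2m_j+2},\quad j=1,\dots,K.
\end{equation}
\end{thm}

\begin{remark}
The sequences $T_{\chi_j}\alpha$ add up to $\alpha$. For integer $m_j$, each sequence in \eqref{cond} is an explicit polynomial in $\alpha_n,\dots,\alpha_{n+d}$ and their conjugates. If all $m_j$ equal $m$, then \eqref{cond} says that $T_P\alpha\in\ell^2$ and $\alpha\in\ell^{2m+2}$.
\end{remark}

With one critical point the nonlinear terms can be dropped. Let $(S\alpha)_n=\alpha_{n+1}$, and define $(1-S)^m$ by the binomial series.

\begin{thm}\label{Tsingle}
For every real $m>0$, the condition $\int(1-\cos\theta)^m\log w(\theta)\,d\theta>-\infty$ is equivalent to $\alpha\in\ell^{2m+2}$ and $(1-S)^m\alpha\in\ell^2$.
\end{thm}

For integer $m$ this was conjectured by Simon \cite[Section 2.8]{OPUC1}, who proved it for $m=1$. Simon--Zlato\v s \cite{SZ} proved it for $m=2$, Golinskii--Zlato\v s \cite{GZ} assuming $\alpha\in\ell^4$, and Lukic \cite{L2} assuming $(1-S)\alpha\in\ell^2$. For all integers $m$, sufficiency of the conditions on $\alpha$ is due to Yan \cite{Y1}, and necessity is the subject of a preprint of Piao \cite{P2}. We use none of these results, and we know of no earlier one for noninteger $m$.

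For several critical points, Lukic disproved Simon's original conjecture and proposed a replacement.

\begin{conj}[\cite{L1}]\label{CL}
For $m_j\in\N$, \eqref{szego} holds if and only if $\alpha=\sum_j\beta^{(j)}$ with $(S-\bar z_j)^{m_j}\beta^{(j)}\in\ell^2$ and $\beta^{(j)}\in\ell^{2m_j+2}$.
\end{conj}

As in Breuer--Simon--Zeitouni \cite{BSZ}, these conditions can be restated without a decomposition. They are equivalent to
\begin{equation}\label{lin}
L_P\alpha\in\ell^2\qquad\text{and}\qquad L_{\chi_j}\alpha\in\ell^{2m_j+2},\quad j=1,\dots,K.
\end{equation}
Indeed, $L_{\phi\psi}=L_\phi L_\psi$ and $L_{t_j}=1-z_jS$. Given \eqref{lin}, take $\beta^{(j)}=L_{\chi_j}\alpha$ and note that $P$ divides $t_j^{m_j}\chi_j$. Given a decomposition, note that $t_i^{m_i}$ divides $P$ and every $\chi_j$ with $j\ne i$. Thus Conjecture~\ref{CL} is the linearization of Theorem~\ref{Tmain}.

The conjecture holds for two simple critical points \cite{SZ}, and \cite{BSZ} proves sufficiency for antipodal points of orders $2$ and $1$ and real $\alpha$. A general proof was announced in \cite{P1}. However, Yan \cite{Y2} showed that sufficiency fails for $(z_1,z_2)=(1,i)$ and $m_1=m_2=3$, and pointed out that a correct theorem must account for mixed frequencies. Theorem~\ref{Tmain} is such a theorem, and it lets us locate the threshold.

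\begin{thm}\label{Trange}
Let $m_1,\dots,m_K\in\N$.
\begin{enumerate}[(i)]
\item If $m_i+m_j\le4$ for all $i\ne j$, then Conjecture~\ref{CL} is true.
\item Suppose that for some $i\ne j$ we have $m_i\ge m_j$, $m_i+m_j\ge5$ and $z_i^2\bar z_j\notin\{z_1,\dots,z_K\}$. Then both implications in Conjecture~\ref{CL} are false.
\end{enumerate}
\end{thm}

In the remaining special positions, such as two antipodal points with $m_1+m_2\ge5$, Theorem~\ref{Tmain} still applies, but we do not decide whether \eqref{cond} can be linearized.

We now describe the method. Set $\alpha_n=0$ and $f_n=z^{-n}f$ for $n<0$, so that the recursion in \eqref{schur} holds on $\Z$. We write $\|\cdot\|_q$ for the norm of $\ell^q(\Z)$. For $\phi\in H^\infty$, let
\begin{equation}\label{Idef}
I_\phi(f)=\int|\phi|^2\log\frac1{1-|f|^2}\,\frac{d\theta}{2\pi}=\sum_{k\ge1}\frac1k\sum_{p\in\Z}|\ip{f^k}{z^p\phi}|^2 ,
\end{equation}
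where the second equality is Parseval's identity.

\begin{thm}\label{Tsum}
For every $\phi\in H^\infty$,
\begin{equation}\label{sum}
I_\phi(f)\ge\sum_{n\in\Z}\sum_{k\ge1}\frac1k\sum_{p=0}^{k-1}|\ip{z^pf_n^k}\phi|^2 .
\end{equation}
Equality holds in $[0,\infty]$ if $\alpha$ is finitely supported or if $\phi$ is a polynomial.
\end{thm}

For $\phi=1$ this is Verblunsky's form of Szeg\H o's theorem. For $\phi=(1-\bar\zeta z)^{-1}$, the case of equality is the entropy formula of Bessonov--Denisov \cite{BD}, and \eqref{sum} was found by polarizing their formula. Unlike the sum rules of \cite{GZ,BSZ,Y1}, it has no terms of indefinite sign. Keeping only $k=1$ gives
\begin{equation}\label{bessel}
\|T_\phi\alpha\|_2^2\le I_\phi(f).
\end{equation}
From the sum rule we deduce the following.

\begin{thm}\label{Test}
\begin{enumerate}[(i)]
\item If $I_P(f)<\infty$, then $T_{\chi_j}\alpha\in\ell^{2m_j+2}$ for every $j$.
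\item There are $\epsilon,C>0$, depending only on $P$, such that for finitely supported $\alpha$ with $\|\alpha\|_\infty\le\epsilon$,
\[
I_P(f)\le C\|T_P\alpha\|_2^2+C\sum_j\|T_{\chi_j}\alpha\|_{2m_j+2}^{2m_j+2}.
\]
\end{enumerate}
\end{thm}

What is left is truncation and semicontinuity, in the manner of Killip--Simon \cite{KS}. Let $\alpha^N=\alpha\mathbf 1_{[0,N)}$, with Schur iterates $f_n^N$. For $0\le n<N$, the first $N-n$ Taylor coefficients of $f^N_n$ and $f_n$ agree. In particular $(f_0^N)^k\to f^k$ weakly in $H^2$, so \eqref{Idef} and Fatou's lemma give
\begin{equation}\label{lsc}
I_\phi(f)\le\liminf_{N\to\infty}I_\phi(f^N_0).
\end{equation}
Also, $f_n^N$ vanishes to order at least $|n|$ at the origin for $n<0$, and $f^N_n=0$ for $n\ge N$. By Cauchy--Schwarz, for $q\ge2$,
\begin{equation}\label{trunc}
\|T_\phi\alpha^N\|_q\le\|T_\phi\alpha\|_{\ell^q(\N_0)}+3\Bigl(\sum_pp|\hat\phi(p)|^2\Bigr)^{1/2}.
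\end{equation}
The last sum is finite for $\phi=P$, because $\hat P(p)=O(p^{-1-\min m_j})$.

\begin{proof}[Proof of Theorem~\ref{Tmain}]
We have $w=(1-|f|^2)/|1-zf|^2$ a.e., and $\log|1-zf|\in L^1$ because $1-zf$ is a nonzero $H^\infty$ function. So \eqref{szego} is equivalent to $I_P(f)<\infty$. This implies \eqref{cond} by \eqref{bessel} and Theorem~\ref{Test}(i).

Conversely, assume \eqref{cond}. Then $\alpha=\sum_jT_{\chi_j}\alpha$ tends to $0$. On $\partial\D$ we have $1-|f_{n+1}|^2=\rho_n^2(1-|f_n|^2)/|1-\bar\alpha_nf_n|^2$, so finiteness of $I_P(f_n)$ does not depend on $n$. After removing finitely many coefficients we may therefore assume $\|\alpha\|_\infty\le\epsilon$. By Theorem~\ref{Test}(ii) and \eqref{trunc}, $I_P(f_0^N)$ is bounded in $N$, and \eqref{lsc} finishes the proof.
\end{proof}

Sections~\ref{S2} and~\ref{S3} contain the proofs of Theorems~\ref{Tsum} and~\ref{Test}. Theorems~\ref{Tsingle} and~\ref{Trange} are derived in Sections~\ref{S4} and~\ref{S5}.

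\section{Proof of Theorem~\ref{Tsum}}\label{S2}

For analytic $h:\D\to\D$, define the following quantities in $[0,\infty]$:
\[
\cD(h)=\sum_{k\ge1}\frac1k\sum_{p\ge1}|\ip{h^k}{z^p\phi}|^2,\qquad
\cQ(h)=\sum_{k\ge1}\frac1k\sum_{p=0}^{k-1}|\ip{z^ph^k}{\phi}|^2 .
\]
Shifting the index $p$ shows that
\begin{equation}\label{shift}
\cD(zh)=\cD(h)+\cQ(h),\qquad \lim_{n\to\infty}\cD(z^nh)=I_\phi(h).
\end{equation}

\begin{lemma}\label{Lmob}
For every $a\in\D$, $\cD(\Phi_a\circ h)=\cD(h)$.
\end{lemma}

\begin{proof}
Fix $p\ge1$. The functional $G\mapsto\ip{G\circ h}{z^p\phi}$ annihilates constants, since $z^p\phi$ vanishes at $0$. The Dirichlet integral $\frac1\pi\int_\D|G'|^2dA$ equals $\sum_kk|\hat G(k)|^2$. Hence
\[
\sum_{k\ge1}\frac1k|\ip{h^k}{z^p\phi}|^2=\sup_G|\ip{G\circ h}{z^p\phi}|^2,
\]
where $G$ ranges over functions analytic near $\overline\D$ with Dirichlet integral at most $1$. The map $G\mapsto G\circ\Phi_a$ is a bijection of this class, so the supremum is the same for $h$ and $\Phi_a\circ h$. Now sum over $p$.
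\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tsum}]
By Lemma~\ref{Lmob} and \eqref{shift},
\[
\cD(f_n)=\cD(zf_{n+1})=\cD(f_{n+1})+\cQ(f_{n+1}),
\]
and $\cD(f_n)\to I_\phi(f)$ as $n\to-\infty$. Thus, for every $N$,
\[
I_\phi(f)=\sum_{n\le N}\cQ(f_n)+\cD(f_N).
\]
This proves \eqref{sum}. It also proves equality for finitely supported $\alpha$, where $f_N=0$ for large $N$.

Let $\phi\neq0$ be a polynomial of degree $s$, and suppose $\sum_n\cQ(f_n)<\infty$. Since $\ip{z^sf_n^{s+1}}\phi=\alpha_n^{s+1}\overline{\hat\phi(s)}$, we have $\alpha_n\to0$. For $N>s$ and $n<N-s$, $\cQ(f_n^N)=\cQ(f_n)$. For the $s$ indices $N-s\le n<N$, $\sup_\D|f_n^N|\to0$ as $N\to\infty$, and so $\cQ(f_n^N)\to0$. Therefore $I_\phi(f_0^N)\to\sum_n\cQ(f_n)$, and \eqref{lsc} gives the reverse inequality.
\end{proof}

\section{Proof of Theorem~\ref{Test}}\label{S3}

From now on, $C$ denotes constants that depend only on $P$ and other fixed polynomials. Further dependence is shown by subscripts. Write $\phi^\#(z)=\overline{\phi(1/\bar z)}$, so that $\ip h\phi=\frac1{2\pi i}\oint_{\partial\D}h\phi^\#\frac{dz}z$. The maximal function
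\[
\cM a(n)=\sup_{L\ge1}\frac1L\sum_{0\le p<L}|a_{n+p}|
\]
is bounded on $\ell^q$ for $q>1$. Partial summation gives $\sum_{p\ge0}x^p|a_{n+p}|\le\cM a(n)/(1-x)$ for $0\le x<1$. Finally, let
\[
\Omega_j(y)=\{z\in\D:\ |z-z_j|\le3(1-|z|),\ 1-|z|\ge y/4\}.
\]

\begin{lemma}\label{LLP}
Fix $j$ and an integer $1\le l\le M_j$. Let $\chi$ be a polynomial vanishing to order at least $l-1$ at $z_j$, and to order at least $M_i$ at $z_i$ for $i\ne j$. If $I_P(f)<\infty$, there is a sequence $A$ with $\|A\|_2^2\le CI_P(f)$ such that
\begin{equation}\label{LP}
|\ip{f_n}\chi|\le Cy^l\sup_{\Omega_j(y)}|f_n|+y^{l-m_j-1}A_n,\qquad n\in\Z,\quad 0<y\le\tfrac12 .
\end{equation}
In particular, $T_\chi\alpha\in\ell^{(2m_j+2)/l}$.
\end{lemma}

\begin{proof}
To simplify notation, take $z_j=1$. Fix an integer $J>\max(\deg\chi,m_j+1)$. For $y\in\{\frac12,\frac14,\dots\}$ put $x=1-y$ and
\[
\psi_y=\Bigl(\frac y{1-xz}\Bigr)^J,\qquad\phi_y=(1-\psi_y)^J .
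\]
On $\partial\D$, $|\phi_y|\le C\min(1,|1-z|/y)^J$. Since $0<m_j+1-l<J$,
\[
\sum_yy^{2(m_j+1-l)}|\chi\phi_y|^2\le C|\chi|^2|1-z|^{2(m_j+1-l)}\le C|P|^2 .
\]
By \eqref{bessel}, the sequence given by $A_n^2=\sum_yy^{2(m_j+1-l)}|\ip{f_n}{\chi\phi_y}|^2$ obeys $\|A\|_2^2\le CI_P(f)$.

Next, $\psi_y^\#=(yz/(z-x))^J$ and $J>\deg\chi$, so the only pole of $\chi^\#(1-\phi_y^\#)/z$ is at $x$. On the circle $|z-x|=y/2$ this function is $O(y^{l-1})$. Moving the contour there gives
\[
|\ip{f_n}{\chi(1-\phi_y)}|\le Cy^l\max_{|z-x|=y/2}|f_n| .
\]
For arbitrary $y\le\frac12$, use the dyadic number in $(y/2,y]$, whose circle lies in $\Omega_j(y)$. This proves \eqref{LP} after multiplying $A$ by a constant. For the last claim, use $|f_n|\le1$ and let $y\downarrow A_n^{1/(m_j+1)}$, which is allowed for all but finitely many $n$.
\end{proof}

The case $l=1$, $\chi=\chi_j$ is Theorem~\ref{Test}(i). For part (ii) we need two more lemmas. The first says that approximate solutions of the Schur recursion are close to the true one.

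\begin{lemma}\label{Lstab}
If $|\alpha_n|\le\frac12$ and $|h_n|\le\frac12$ for all $n$, then for $z\in\D$,
\[
|f_n(z)-h_n|\le C\sum_{p\ge0}|z|^p\,|zh_{n+p+1}-\Phi_{\alpha_{n+p}}(h_{n+p})| .
\]
In particular, $|f_n(z)|\le C\sum_{p\ge0}|z|^p|\alpha_{n+p}|$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the distance given by the metric $|d\xi|/(1-|\xi|^2)$, and let $\varrho_n=\varrho(f_n(z),h_n)\ge|f_n(z)-h_n|$. The maps $\Phi_a$ are isometries, and multiplication by $z$ contracts $\varrho$ by the factor $|z|$. Hence
\[
\varrho_n=\varrho(zf_{n+1}(z),\Phi_{\alpha_n}(h_n))\le|z|\varrho_{n+1}+C|zh_{n+1}-\Phi_{\alpha_n}(h_n)|,
\]
since the last two points have modulus at most $4/5$. For fixed $z$, the $\varrho_n$ are bounded by the Schwarz--Pick lemma, so the inequality can be iterated.
\end{proof}

The second says that $P$ almost annihilates rational functions with poles at the critical points. Below, $\sum'_j$ is the sum over those $j$ with $m_j\notin\N$. In the $j$th term, functions under an integral in $y$ are evaluated at $(1-y)z_j$. For integer orders, all such terms are absent.

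\begin{lemma}\label{Lcont}
Let $h\in H^\infty$, and let $G$ be rational with poles only at the $z_j$ and $G(\infty)=0$. If $0<r_j\le r_0$, where $r_0$ depends only on $P$, then
\begin{multline*}
|\ip hP|\le C\int_{|z|=1/2}|h-G|\,|dz|+C\sum_jr_j^{m_j+1}\max_{|z-z_j|=r_j}|G|\\
+C{\sum_j}'\Bigl(\int_0^{r_j}|h|\,y^{m_j}dy+\int_{r_j}^{1/2}|h-G|\,y^{m_j}dy\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
In $|z|>\frac12$, the function $P^\#=\prod_j(1-z_j/z)^{m_j}$ is analytic off the slits $[z_j/2,z_j]$ with $m_j\notin\N$, and $|P^\#|\le C|z-z_j|^{m_j}$. So $\ip hP=\frac1{2\pi i}\int_\Gamma hP^\#\frac{dz}z$, where $\Gamma$ consists of the circle $|z|=\frac12$ and both banks of the slits. Form $\Gamma'$ from $\Gamma$ by deleting the parts within distance $r_j$ of $z_j$ and adding the circles $|z-z_j|=r_j$. Outside $\Gamma'$, the function $GP^\#/z$ is analytic and $O(z^{-2})$ at infinity, so its integral over $\Gamma'$ is zero. Subtract the two integrals.
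\end{proof}

\begin{proof}[Proof of Theorem~\ref{Test}(ii)]
Write $I=I_P(f)$, which is finite since $\sup_\D|f|<1$. Put
\[
q_j=2m_j+2,\qquad\beta^{(j)}=T_{\chi_j}\alpha,\qquad B=\sum_j\|\beta^{(j)}\|_{q_j}^{q_j}.
\]
The symbol $o(1)$ refers to $\epsilon\to0$, uniformly in $\alpha$ and $n$. By Lemma~\ref{Lstab}, $|f_n(z)|\le C\epsilon/(1-|z|)$.

\emph{Step 1: rational approximation.} Let $R=\prod_jt_j^{M_j}$. Dividing the Taylor polynomial of $Rf_n$ of degree $d-1$ by $R$, we obtain the unique function
\[
g_n=\sum_ju_{n,j},\qquad u_{n,j}=\sum_{l=1}^{M_j}c_{j,l}(n)\,t_j^{-l},
\]
such that $E_n=f_n-g_n=O(z^d)$. Then $c_{j,l}(n)=\ip{f_n}{\chi_{j,l}}$, where the $\chi_{j,l}$ form the basis of polynomials of degree less than $d$ that is dual to the $t_j^{-l}$. For any polynomial $\chi$,
\begin{equation}\label{dual}
\overline{\ip{t_j^{-l}}\chi}=\frac1{(l-1)!}\,\frac{d^{l-1}}{d\xi^{l-1}}\bigl[\xi^{l-1}\chi(z_j\xi)\bigr]_{\xi=1}.
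\end{equation}
So $\chi$ annihilates $t_j^{-1},\dots,t_j^{-l}$ exactly when it vanishes to order at least $l$ at $z_j$. It follows that Lemma~\ref{LLP} applies to $\chi_{j,l}$, that $\ip{t_i^{-l}}{\chi_j}=\delta_{ij}$ for $l\le M_i$, and hence that $\beta_n^{(j)}=u_{n,j}(0)=\sum_lc_{j,l}(n)$.

Let $N_j=\max_l|c_{j,l}|^{1/l}$. Since $c_{j,l}=O(\epsilon)$, we have $N_j\le C\epsilon^{1/M_j}$. Moreover,
\begin{equation}\label{ubound}
|u_{n,j}(z)|\le CN_j(n)/|z-z_j|\qquad\text{if }|z-z_j|\ge N_j(n).
\end{equation}
We measure the remainder by
\[
\cE_n^2=\int_{|z|=1/2}|E_n|^2|dz|+{\sum_j}'\int_0^{1/2}|E_n|^2y^{2m_j+1}dy,
\]
and claim that
\begin{equation}\label{Ebound}
\cE_n\le C\epsilon,\qquad\|\cE\|_2^2\le CI .
\end{equation}
For noninteger $m_j$ we have $-1<2m_j+1-2M_j<1$. The first bound then follows from $|E_n((1-y)z_j)|\le C\epsilon y^{-M_j}$.

For the second, note that $R=cz^d\bar R$ on $\partial\D$ with $|c|=1$. So the coefficient of $z^{d+p}$ in $Rf_n$ is $c\ip{f_n}{z^pR}$, and
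\[
R(\zeta)E_n(\zeta)=c\,\zeta^d\,\ip{f_n}{R/(1-\bar\zeta z)},\qquad\zeta\in\D.
\]
By \eqref{bessel},
\[
\sum_n|E_n(\zeta)|^2\le\frac1{|R(\zeta)|^2}\int\frac{|R|^2}{|1-\bar\zeta z|^2}\log\frac1{1-|f|^2}\,\frac{d\theta}{2\pi}.
\]
For $|\zeta|=\frac12$ this is at most $CI$. For $\zeta=(1-y)z_j$, integrate in $y$ using
\[
|R|^2\int_0^\infty\frac{y^{2m_j+1-2M_j}}{(y+|t_j|)^2}\,dy=C|R|^2|t_j|^{2m_j-2M_j}\le C|P|^2 .
\]
This proves \eqref{Ebound}.

\emph{Step 2: an approximate solution at $z_j$.} Fix $j$ and put
\[
h_n=\sum_{i\ne j}u_{n,i}(z_j),\qquad\kappa_j(n)=|z_jh_{n+1}-\Phi_{\alpha_n}(h_n)|,\qquad W_j=\cM\kappa_j .
\]
All three are $O(\epsilon)$. Since $|zh_{n+1}-\Phi_{\alpha_n}(h_n)|\le\kappa_j(n)+C\epsilon|z-z_j|$, Lemma~\ref{Lstab} gives
\begin{equation}\label{fbound}
\sup_{\Omega_j(y)}|f_n|\le C\epsilon+CW_j(n)/y .
\end{equation}
We claim that
\begin{equation}\label{kappa}
\kappa_j\le C\Bigl(|\beta^{(j)}|+N_j^2+\cE+\sum_iN_i^{m_i+1}\Bigr).
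\end{equation}
Fix $n$, and let $s=\sum_l|c_{j,l}|\le|\beta^{(j)}|+CN_j^2$. Set
\[
g^0=g_n-u_{n,j},\qquad G(z)=\frac{\Phi_{\alpha_n}(g^0(z))-\Phi_{\alpha_n}(g^0(0))}z .
\]
Since $g^0(0)=\alpha_n-\beta_n^{(j)}$, we have $\Phi_{\alpha_n}(g^0(0))=O(s)$. Therefore $z_jG(z_j)=\Phi_{\alpha_n}(h_n)+O(s)$. By \eqref{schur}, the norm of $f_{n+1}-G$ in $L^2$ of the circle $|z|=\frac12$ is $O(s+\cE_n)$.

By \eqref{ubound}, for a suitable constant $C_0$ we have $|g^0|\le\frac12$ outside the small discs $|z-z_i|<C_0N_i$, $i\ne j$. There $G$ is analytic and bounded by $C$, and $G(\infty)=0$. Cauchy's formula gives
\[
G=\sum_{i\ne j}\sum_{l\ge1}c'_{i,l}\,t_i^{-l},\qquad|c'_{i,l}|\le C(C_0N_i)^l .
\]
Let $G_0$ be the part of this sum with $l\le M_i$. Then $G-G_0=O(\sum_iN_i^{m_i+1})$ for $|z|\le\frac12$ and at $z_j$. The rule that produces $h_{n+1}$ from $f_{n+1}$ is a fixed linear functional of the first $d$ Taylor coefficients, and it sends $G_0$ to $G_0(z_j)$. Hence $h_{n+1}=G(z_j)+O(s+\cE_n+\sum_iN_i^{m_i+1})$, which proves \eqref{kappa}.

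\emph{Step 3: the size of the poles.} Let $V=\sum_j(N_j+W_j)^{m_j+1}$. Then $V=o(1)$, and $\|V\|_2<\infty$ because $N_j$ and $\kappa_j$ are finitely supported. We claim that for every $\eta>0$ and all sufficiently small $\epsilon$,
\begin{equation}\label{Vbound}
\|V\|_2^2\le\eta I+C_\eta B .
\end{equation}
Let $A$ be the sum of the sequences that Lemma~\ref{LLP} provides for all $\chi_{j,l}$. Fix $j$ and $n$, and write $a=A_n^{1/(m_j+1)}$. For $\lambda\ge1$, take $y=\lambda a+W_j$ in \eqref{LP} and \eqref{fbound}, passing to the limit if this number is $0$. If $y\le\frac12$, we get
\[
|c_{j,l}|\le C\epsilon y^l+CW_jy^{l-1}+\lambda^{l-m_j-1}a^l .
\]
Taking $l$th roots and using Young's inequality, we find that for every $\gamma>0$,
\[
N_j\le(C\epsilon^{1/M_j}+\gamma)y+C_\gamma W_j+\lambda^{-(m_j+1-M_j)/M_j}a .
\]
This also holds for $y>\frac12$, since $N_j\le C\epsilon^{1/M_j}$. Choose $\lambda$ large, and then $\gamma$ and $\epsilon$ small. This makes the total coefficient of $a$ as small as we wish. Raising to the power $q_j$ and summing, we obtain
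\[
\|V\|_2^2\le\tfrac\eta4I+C_\eta\sum_j\|W_j\|_{q_j}^{q_j}.
\]
Since $q_j>2$ and $N_j,\cE,V=o(1)$, the maximal inequality, \eqref{kappa} and \eqref{Ebound} give
\[
\|W_j\|_{q_j}^{q_j}\le CB+o(1)(I+\|V\|_2^2).
\]
For small $\epsilon$, these two inequalities imply \eqref{Vbound}.

\emph{Step 4: the terms with $k\ge2$.} We claim that for small $\delta>0$, and $\epsilon$ small in terms of $\delta$,
\begin{equation}\label{high}
|\ip{z^pf_n^k}P|\le\frac{C\delta\cE_n+C_\delta V_n}k,\qquad k\ge2,\quad 0\le p<k .
\end{equation}
Fix $n$ and suppress it. With $m_*=\max m_j$, set
\[
X=\cE/\delta+\delta^{-m_*-1}V,\qquad r_j=X^{1/(m_j+1)}.
\]
If $X=0$, then $f_n=0$, so assume $X>0$. We have $X=o(1)$ and $N_j+W_j\le\delta r_j$. Apply Lemma~\ref{Lcont} with $h=z^pf_n^k$ and $G=z^pg_n^k$, which vanishes at infinity because $p<k$.

On $|z|=\frac12$ we have $|f_n|,|g_n|\le C\epsilon\le C\delta$, so the first term in the lemma is at most $k(C\delta)^{k-1}\cE$. On $|z-z_j|=r_j$ we have $|g_n|\le C\delta$ by \eqref{ubound}, so the second is at most $(C\delta)^kX$.

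Consider a slit, and let $y_0=W_j/\delta\le r_j$. For $y\ge y_0$, \eqref{fbound} gives $|f_n|\le C\delta\le\frac12$. For $y<y_0$, the Schwarz--Pick lemma then gives $|f_n|\le1-y/(6y_0)$. Hence
\[
\int_0^{r_j}|f_n|^ky^{m_j}dy\le(C\delta)^kX+C(y_0/k)^{m_j+1}\le(C\delta)^kX+C_\delta V/k .
\]
For $y\ge r_j$ we have $|g_n|\le C(N_j/y+\sum_iN_i)\le C\delta$, and so
\[
|f_n^k-g_n^k|\le k(C\delta)^{k-2}(|g_n|+|E_n|)|E_n| .
\]
Now $\int_{r_j}^{1/2}|E_n|^2y^{m_j}dy\le\cE^2/X\le\delta\cE$. Moreover, since $N_i\le X^{1/(m_*+1)}$ and $X=o(1)$,
\[
\int_{r_j}^{1/2}|g_n|^2\frac{dy}y\le C\delta^2+CX^{2/(m_*+1)}\log\frac1X\le C\delta^2 .
\]
By Cauchy--Schwarz, $\int_{r_j}^{1/2}|g_n||E_n|y^{m_j}dy\le C\delta\cE$. Adding these estimates and using $\delta^2X=\delta\cE+C_\delta V$, we get \eqref{high} once $C\delta\le\frac12$.

To conclude, use the case of equality in \eqref{sum}, together with \eqref{high}, \eqref{Ebound} and \eqref{Vbound}:
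\[
I\le\|T_P\alpha\|_2^2+C\delta^2I+C_\delta(\eta I+C_\eta B).
\]
Choose $\delta$, then $\eta$, then $\epsilon$, so that the total coefficient of $I$ on the right is at most $\frac12$.
\end{proof}

\section{Proof of Theorem~\ref{Tsingle}}\label{S4}

Here $P=(1-z)^m$, $M=\lceil m\rceil$, $\chi_1=1$ and $L_P=(1-S)^m$. In view of Theorem~\ref{Tmain}, we must compare $T_P$ with $L_P$. The Schur recursion can be written as $f_n=\alpha_n+zf_{n+1}-z\bar\alpha_nf_nf_{n+1}$, which iterates to
\begin{equation}\label{duh}
f_n=F_n-\cB(\alpha,f,f)_n,\qquad\cB(a,v,v')_n=\sum_{q\ge n}z^{q-n+1}\bar a_qv_qv'_{q+1}.
\end{equation}

\begin{lemma}\label{Llin}
If $\alpha$ is finitely supported and $\|\alpha\|_\infty$ is sufficiently small in terms of $m$, then
\[
\|T_P\alpha-L_P\alpha\|_2\le\tfrac12\|L_P\alpha\|_2+C\|\alpha\|_{2m+2}^{m+1}.
\]
\end{lemma}

\begin{proof}
We compare $\alpha$ with its Newton polynomials, using a maximal function of the kind introduced by Calder\'on \cite{Cal}:
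\[
\pi_n(p)=\sum_{l<M}\binom pl((S-1)^l\alpha)_n,\qquad\cG_n=\sup_{L\ge1}L^{-m-1}\sum_{0\le p<L}|\alpha_{n+p}-\pi_n(p)| .
\]
Clearly $\cG_n\le C\|\alpha\|_\infty$. We first show that
\begin{equation}\label{Gbound}
\|\cG\|_2\le C\|L_P\alpha\|_2 .
\end{equation}
Newton's remainder formula is
\begin{equation}\label{newton}
\alpha_{n+p}-\pi_n(p)=\sum_{q=0}^{p-M}\binom{p-1-q}{M-1}((S-1)^M\alpha)_{n+q}.
\end{equation}
For integer $m$ it gives $\cG\le\cM(L_P\alpha)$. For noninteger $m$, Cauchy--Schwarz gives $\cG_n^2\le\sum_{p\ge1}p^{-2m-1}|\alpha_{n+p}-\pi_n(p)|^2$. For fixed $p$, the left side of \eqref{newton} is a Fourier multiplier applied to $\alpha$. Its symbol is bounded by $C\min\{(p\tau)^M,(p\tau)^{M-1}\}$, where $\tau=|1-e^{i\theta}|$. Since $M-1<m<M$, the squares of the symbols, weighted by $p^{-2m-1}$, add up to at most $C\tau^{2m}$. Plancherel's theorem gives \eqref{Gbound}.

Let $\gamma=\min(m/2,2)$. By \eqref{Gbound} and the maximal inequality, it suffices to prove that for small $\delta$, and $\|\alpha\|_\infty$ small in terms of $\delta$,
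\begin{equation}\label{pointwise}
|\ip{f_n-F_n}P|\le C\delta^\gamma\cG_n+C_\delta\,(\cM\alpha(n))^{m+1}.
\end{equation}
Shift indices so that $n=0$, and write $\pi=\pi_0$, $\cG=\cG_0$, $W=\cM\alpha(0)$. We may assume $W>0$. Fix $z$ with $y=1-|z|\in(0,\frac12]$, and put $\vartheta=3^{-M}$. For sequences on $\N_0$ define
\[
[a]=\sum_p|z|^{\vartheta p}|a_p|,\qquad\|v\|_{(k)}=\sup_p|z|^{3^k\vartheta p}|v_p|,\quad 0\le k\le M .
\]
Directly from the definitions,
\[
\|\cB(a,v,v')\|_{(k+1)}\le[a]\,\|v\|_{(k)}\|v'\|_{(k)},\qquad k<M.
\]
Lemma~\ref{Lstab} gives $\|(f_p(z))_p\|_{(0)}\le C[\alpha]$, and partial summation gives
\begin{equation}\label{brackets}
[\alpha]\le CW/y,\qquad[\alpha-\pi]\le C\cG y^{-m-1}.
\end{equation}

Define the Picard iterates of \eqref{duh} by
\[
v^0=0,\qquad v^1_p=\sum_{q\ge p}z^{q-p}a_q,\qquad v^{k+1}=v^1-\cB(a,v^k,v^k),
\]
and let $\cN(a)=v^M_0-v^1_0$. Suppose $[\alpha],[\pi]\le\lambda\le1$. Induction on $k\le M$ shows that the $\|\cdot\|_{(k)}$ norms of $v^k(\alpha)$ and $v^k(\pi)$ are $O(\lambda)$, that of $f-v^k(\alpha)$ is $O(\lambda^{2k+1})$, and that of $v^k(\alpha)-v^k(\pi)$ is $O([\alpha-\pi])$. Since $\cN(a)=-\cB(a,v^{M-1},v^{M-1})_0$, the function $G=\cN(\pi)$ obeys
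\begin{equation}\label{picard}
|G|\le C\lambda^3,\qquad|f_0-F_0-G|\le C\lambda^{2M+1}+C\lambda^2[\alpha-\pi].
\end{equation}
Also by induction, each $v^k_p(\pi)$ is a polynomial in $p$ and $(1-z)^{-1}$ that vanishes at $z=\infty$, of degree bounded in terms of $m$. So $G$ is a polynomial in $(1-z)^{-1}$ of bounded degree, with $G(\infty)=0$.

Define $r$ by $r^{m+1}=\cG/\delta+(W/\delta)^{m+1}$. It is small when $\|\alpha\|_\infty$ is. For $y\ge r$, \eqref{brackets} allows $\lambda=C\delta r/y$, and \eqref{picard} gives
\[
|G|\le C\delta^3,\qquad|f_0-F_0-G|\le C\delta^3\bigl((r/y)^{2M+1}+(r/y)^{m+3}\bigr).
\]
Both exponents exceed $m+1$. The bound on $G$ for $1-z\in[r,2r]$ extends to the circle $|1-z|=r$, by scaling and equivalence of norms on polynomials of bounded degree. For $y\le r$, \eqref{duh} and \eqref{brackets} give
\[
|f_0-F_0|\le C\min\{W/y,(W/y)^3\}\le C(\delta r/y)^{1+\gamma}.
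\]
Lemma~\ref{Lcont} with $h=f_0-F_0$ now gives $|\ip{f_0-F_0}P|\le C\delta^{1+\gamma}r^{m+1}$, which is \eqref{pointwise}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tsingle}]
Let $q=2m+2$ and $\alpha\in\ell^q$. We must show that $T_P\alpha\in\ell^2$ if and only if $L_P\alpha\in\ell^2$. After removing finitely many coefficients, we may assume $\|\alpha\|_\infty$ is small. By Lemma~\ref{Llin}, $\|T_P\alpha^N\|_2$ is bounded in $N$ if and only if $\|L_P\alpha^N\|_2$ is.

By \eqref{trunc} and Fatou's lemma, the former is equivalent to $T_P\alpha\in\ell^2$. Similarly, the latter is equivalent to $L_P\alpha\in\ell^2$. Indeed, by H\"older's inequality, the error caused by truncation at distance $k$ from a cut is at most
\[
\sum_{p\ge k}|\hat P(p)||\alpha_{n+p}|\le C\|\alpha\|_q\,k^{-m-1/q},
\]
which is square summable in $k$ since $m+1/q>\frac12$.
\end{proof}

\section{Proof of Theorem~\ref{Trange}}\label{S5}

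We must compare \eqref{cond} with \eqref{lin}. Each of them implies $\alpha\in\ell^{2\max m_j+2}$. By \eqref{duh}, the Taylor coefficients of $f_n$ contain only monomials of odd degree, and their cubic part is given by $F_n^{(3)}=-\cB(\alpha,F,F)_n$. If the sequences $u_1^n$, $u_2^n$, $u_3^n$ with $|u_i|=1$ are substituted for the three occurrences of $\alpha$, this expression becomes
\begin{equation}\label{cubic}
-\frac{(\bar u_1u_2u_3)^n\,u_3z}{(1-\bar u_1u_2u_3z)(1-u_2z)(1-u_3z)} .
\end{equation}
By \eqref{dual}, pairing with $P$ annihilates $t_j^{-l}$ for $l\le m_j$.

\begin{proof}[Proof of (i)]
For $K=1$, rotate the measure and use Theorem~\ref{Tsingle}. If all $m_j\le2$, either set of conditions gives $\alpha\in\ell^6$. Then $T_\phi\alpha-L_\phi\alpha\in\ell^2$ for every polynomial $\phi$, and we are done.

The remaining case is $m_1=3$ and $m_j=1$ for $j\ge2$, and we may take $z_1=1$. Assume either \eqref{cond} or \eqref{lin}. Then $\alpha\in\ell^8$, so $T_\phi\alpha-L_\phi\alpha\in\ell^{8/3}\subset\ell^4$ for every polynomial $\phi$. Hence the conditions involving the $\chi_j$ hold in both \eqref{cond} and \eqref{lin}. In particular, $\beta=L_{\chi_1}\alpha\in\ell^8$ and $\alpha-\beta\in\ell^4$.

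We claim that $(S-1)\beta\in\ell^4$. Under \eqref{cond}, Theorem~\ref{Tmain} and Lemma~\ref{LLP} with $l=2$ give $T_{t_1\chi_1}\alpha\in\ell^4$, and so $(1-S)\beta=L_{t_1\chi_1}\alpha\in\ell^4$. Under \eqref{lin}, we have $b=(S-1)^3\beta\in\ell^2$, and the claim is a discrete Gagliardo--Nirenberg inequality, as used in \cite{BSZ,Y1}. To see it, compare $\beta$ with its quadratic Newton polynomial on $L\ge3$ points. By \eqref{newton},
\[
|(S-1)\beta|\le C(L^{-1}\cM\beta+L^2\cM b).
\]
Optimizing in $L$ gives $|(S-1)\beta|\le C(\cM\beta)^{2/3}(\cM b)^{1/3}+C\cM b\in\ell^4$.

Modulo $\ell^2$, the sequence $T_P\alpha-L_P\alpha$ equals $\ip{F_n^{(3)}}P$. Since $\ell^8\cdot\ell^8\cdot\ell^4\subset\ell^2$, we may replace $\alpha$ by $\beta$ in this cubic form. By \eqref{cubic} and $m_1=3$, the form vanishes on constant sequences. It is therefore a finite sum of products of two entries of $\beta$ and one entry of $(S-1)\beta$, up to conjugation, and so lies in $\ell^2$. Thus $T_P\alpha-L_P\alpha\in\ell^2$.
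\end{proof}

\begin{proof}[Proof of (ii)]
We use Wigner--von Neumann test sequences, as suggested in \cite{L2}. The first one below generalizes the example in \cite{Y2}. Relabel so that $(i,j)=(1,2)$, and note that $m_1\ge3$. Put $u=\bar z_1$, $v=\bar z_2$ and $\omega=u^2\bar v$, so that $P(\bar\omega)\ne0$. Choose
\[
(a,b)=\bigl(\tfrac17,\tfrac3{14}\bigr)\ \text{ if }m_2\ge2,\qquad(a,b)=\bigl(\tfrac19,\tfrac5{18}\bigr)\ \text{ if }m_2=1 .
\]
In both cases
\[
a>\tfrac1{2m_1+2},\qquad b>\tfrac1{2m_2+2},\qquad2a+b=\tfrac12,\qquad b>a>\tfrac1{10}.
\]
For $s\in\mathbb R$, let $\tau_n=s\sum_{1\le k<n}k^{-2a}$ and
\[
U_n=n^{-a}u^n,\quad V_n=n^{-b}v^ne^{i\tau_n},\quad Y_n=n^{-2a}V_n,\quad Z_n=U_n^2\bar V_n .
\]
Then $|Y_n|=|Z_n|=n^{-1/2}$. For $c\in\mathbb C$, take $\alpha_n=U_n+V_n+cZ_n$ for large $n$, and $\alpha_n=0$ otherwise.

Write $\equiv$ for equality modulo $\ell^2$, coefficient by coefficient in the case of power series. Monomials of degree at least $5$ are negligible, and so are cubic ones containing $Z$ or two factors $V$. Thus $f_n\equiv F_n+F_n^{(3)}$. Expanding the slowly varying factors and using \eqref{cubic}, we find
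\begin{align*}
F_n&\equiv\frac{U_n}{1-uz}+\frac{V_n}{1-vz}+\frac{is\,vz\,Y_n}{(1-vz)^2}+\frac{cZ_n}{1-\omega z},\\
F_n^{(3)}&\equiv-\frac{n^{-2a}uz\,U_n}{(1-uz)^3}-\frac{(u+v)z\,Y_n}{(1-uz)(1-vz)^2}-\frac{uz\,Z_n}{(1-\omega z)(1-uz)^2}.
\end{align*}
Define
\[
is_0=\frac{1+u\bar v}{1-u\bar v},\qquad c_0=\frac{u\bar\omega}{(1-u\bar\omega)^2}.
\]
Here $s_0$ is real and $c_0\ne0$. By partial fractions,
\begin{equation}\label{pf}
f_n\equiv\sum_{l=1}^3O(n^{-a})\,t_1^{-l}+O(n^{-b})\,t_2^{-1}+i(s-s_0)Y_n\,t_2^{-2}+\frac{(c-c_0)Z_n}{1-\omega z},
\end{equation}
where the $O$ symbols stand for scalars. With $\sigma=\ip{t_2^{-2}}P$, it follows that
\[
T_P\alpha\equiv i(s-s_0)\sigma Y+(c-c_0)\overline{P(\bar\omega)}Z,\qquad L_P\alpha\equiv is\sigma Y+c\,\overline{P(\bar\omega)}Z .
\]
A combination of $Y$ and $Z$ in which $Z$ has a nonzero coefficient is not in $\ell^2$. This is because $(S-v)Y\equiv0$, $(S-v)Z\equiv(\omega-v)Z$ and $\omega\ne v$.

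For $s=c=0$, the decomposition $U+V$ obeys the conditions of Conjecture~\ref{CL}. However, $T_P\alpha\notin\ell^2$, so \eqref{szego} fails by Theorem~\ref{Tmain}.

For $s=s_0$ and $c=c_0$, \eqref{pf} shows that, modulo $\ell^2$,
\[
T_P\alpha\equiv0,\quad T_{\chi_1}\alpha=O(n^{-a}),\quad T_{\chi_2}\alpha=O(n^{-b}),\quad T_{\chi_j}\alpha\equiv0\ \ (j\ge3).
\]
So \eqref{szego} holds by Theorem~\ref{Tmain}. However, $L_P\alpha\notin\ell^2$, so the decomposition in Conjecture~\ref{CL} does not exist.
\end{proof}

\end{document}
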